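\documentclass[11pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\bpf}{\noindent\emph{Proof: }}
\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Guessing Cuts: Support Structure and\\ the Complexity of Horn Translation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Horn theory can be described by a formula or by the list of its
characteristic models. This paper determines how hard it is to pass from one
description to the other, a question dating from the early 1990s. We first show
that the complement of a missing model can either be separated from the listed
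ones by a few short derivations, or be covered by a few of them. From this we
obtain an algorithm, modeled on facet guessing in LP decoding, that decides
whether a list is complete in time $2^{O(\sqrt N\log^3 S)}$, where $N$ is the
number of variables and $S$ is the size of the instance. We then prove that the
problem is coNP-complete, even for acyclic formulas with at most two premises
per implication, and that under the exponential time hypothesis the exponent
must be of order at least $\sqrt N$. It follows that neither direction of
translation has an output-polynomial algorithm unless $\mathrm P=\mathrm{NP}$.
The same holds for computing a minimum cover of the functional dependencies of a
table, or the canonical basis of a formal context.
\end{abstract}

\section{Introduction}

Horn formulas are conjunctions of implications
$a_1\wedge\dots\wedge a_r\to a$. They are the basic language of logic
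programming, of functional dependencies in databases, and of closure systems.
The models of such a formula are closed under intersection. They are therefore
determined by the \emph{characteristic models}, those that are not intersections
of other models. A Horn theory thus has two descriptions, much as a polytope has
its inequalities and its vertices, and either can be exponentially shorter than
the other~\cite{KKS}. The \emph{translation problem} asks for one description
given the other, with running time measured against the combined length of both.
Its two directions hinge on one decision problem, which we call \emph{Horn
verification}: given a formula and a list of its models, is every model an
intersection of listed ones?

\subsection{Background and previous work}

The problem has been studied in databases, through Armstrong
relations~\cite{MR,EG}, in knowledge representation~\cite{KPS,KKS,Khardon}, and
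in formal concept analysis, through the canonical basis~\cite{GD,DS}; see
Wild~\cite{Wild} for a survey. Khardon~\cite{Khardon} proved that both
translations are polynomially equivalent to verification, and left their
complexity open. They are at least as hard as hypergraph
dualization~\cite{KPS,EG,Khardon}, which Fredman and Khachiyan~\cite{FK} solved
in quasi-polynomial time. Polynomial or quasi-polynomial algorithms are known
for restricted classes, including ranked formulas~\cite{DNV} and acyclic
formulas of bounded degree~\cite{DOV}. The latter paper records that the problem
remained open even for acyclic formulas.

Hardness has been established for several neighboring tasks. These include
listing the maximal models of a Horn formula~\cite{KSS}, intersecting theories
given by their models~\cite{EIM}, dualizing in a lattice given by one of the two
descriptions~\cite{BK17,DN}, and recognizing a premise of the canonical
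basis~\cite{BK13}. These reductions do not apply to verification, where both
descriptions must be short at once. As far as we know, neither coNP-hardness nor
a bound subexponential in the number of variables was available for it.

Our starting point is the facet guessing method of Dimakis, Gohari and
Wainwright~\cite{DGW}. When linear programming (LP) decoding returns the wrong
vertex, they guess constraints that are tight at the desired codeword, impose
them, and solve again. On an expander code, each competing pseudocodeword is
slack on a constant fraction of the candidate constraints. A number of guesses
logarithmic in the number of competitors then removes all of them.

\subsection{Our contributions}

We carry this method over to Horn verification. The target is a model missing
from the list, the competitors are the listed models, and forward chaining
replaces the LP solver. There is no expansion hypothesis, and guessing single
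bits may remove only one competitor at a time. We therefore add a stronger kind
of guess, a \emph{cut}, which fixes all the side premises of a short derivation.
The shortest cuts are familiar from algorithms for hypergraph
dualization~\cite{BM}. Our structural result is that when a few cuts do not
suffice, a few competitors cover the target, and guessing those makes progress
instead. For $N$ variables and an instance of size $S$, this yields verification
and both translations in time $2^{O(\sqrt N\log^3S)}$.

We then build instances on which both kinds of guess are slow, and encode
satisfiability in them. As in earlier hardness proofs for
enumeration~\cite{KSS,EIM,BK17}, a few known solutions absorb all inconsistent
assignments. The new ingredient is a ladder of implications that does this while
keeping both descriptions short. It shows that Horn verification is
coNP-complete, which answers Khardon's question and its acyclic case. It also
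shows that, under the exponential time hypothesis (ETH), the exponent of our
algorithm is optimal up to logarithmic factors.

Section~\ref{sec:back} sets up notation, and Section~\ref{sec:struct} contains
the structural results. The algorithm is given in Section~\ref{sec:alg} and the
lower bounds in Section~\ref{sec:hard}. Section~\ref{sec:conc} discusses what
remains open.

\section{Background}
\label{sec:back}

This section restates the problem in terms of complements of models and
describes the test that our algorithm repeats.

\subsection{Horn formulas and supports}

Let $E$ be a set of $N\ge2$ variables, and identify a truth assignment with its
set of true variables. A (definite) Horn formula $\Sigma$ consists of $m$
implications $A\to a$, where $a\in E$ and $A\subseteq E\setminus\{a\}$. A set
$Y\subseteq E$ is a model if $A\subseteq Y$ implies $a\in Y$ for each of them.
The complement of a model will be called a \emph{support}. Thus $X$ is a support
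exactly when
\begin{equation}
\label{eq:supp}
a\in X\quad\Longrightarrow\quad A\cap X\neq\emptyset
\qquad\text{for every implication }A\to a .
\end{equation}
Unions of supports are supports, including the empty union. For example, the
stopping sets of a parity check matrix~\cite{Di} are the supports of the formula
in which each bit of a check is implied by the other bits of that check.

A support is \emph{$b$-minimal} if it contains the variable $b$ and no support
properly contained in it does. It is \emph{irreducible} if it is not the union
of the supports properly contained in it. A support is irreducible if and only
if it is $b$-minimal for some $b$: take $b$ outside that union. The
characteristic models are the complements of the irreducible supports.

Draw an arc from each premise of each implication to its conclusion. The formula
is \emph{acyclic} if this graph has no directed cycle. Its \emph{depth} is then
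the largest number of arcs on a directed path.

Clauses with no positive literal cause no extra difficulty. Add a variable
$\bot$, write such a clause as $A\to\bot$, and add $\bot\to e$ for all $e\in E$.
The only new model is $E\cup\{\bot\}$, the empty intersection.

\subsection{Verification via peeling}

An instance of Horn verification consists of $\Sigma$ and a list $\W$ of at most
$n$ supports, where $n\ge2$. We put $S=N+m+n$. The list is \emph{complete} if
every support is a union of listed supports, or equivalently if every
irreducible support is listed.

Given $U\subseteq E$, repeatedly delete a variable $a$ for which
\eqref{eq:supp} fails on the current set. No deleted variable can belong to a
support inside $U$. Hence this \emph{peeling} process ends, in polynomial time,
with the largest support contained in $U$. We denote that support by $\inn(U)$.

\begin{definition}
A set $U\subseteq E$ is \emph{exposing} if some $a\in\inn(U)$ belongs to no
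listed support contained in $U$.
\end{definition}

\begin{lemma}
\label{lem:expose}
Every irreducible support missing from $\W$ is exposing. Conversely, from an
exposing set one can compute a missing irreducible support in polynomial time.
In particular, Horn verification is in coNP.
\end{lemma}
\bpf Suppose that $X$ is $b$-minimal and not listed. The only support inside $X$
that contains $b$ is $X$ itself, so $X$ is exposing.

Now let $U$ be exposing, with $a$ as in the definition. Go through the variables
$y\in U$ once, deleting $y$ whenever $a\in\inn(U\setminus\{y\})$ for the current
$U$. The final set has a support containing $a$, and by monotonicity none of its
proper subsets does. It is therefore an $a$-minimal support, and it is not
listed by the choice of $a$. \epf

\section{Structure of irreducible supports}
\label{sec:struct}

We now examine how an irreducible support $X$ is placed among other supports.
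The first observation is that removing any variable from $X$ sets off a chain of
forced removals. Each such chain gives a set that avoids $X$ but meets many
other supports. We then show that either a few short chains meet all supports
through some variable of $X$, or $X$ has a small cover.

\subsection{Cascades and cuts}

\begin{definition}
A variable $y_1$ and implications $A_2\to y_2,\dots,A_q\to y_q$ of $\Sigma$
define a \emph{cut of length $q$}, namely the set
\[
(A_2\cup\dots\cup A_q)\setminus\{y_1,\dots,y_q\}.
\]
They form a \emph{cascade in $X$} from $y_1$ to $y_q$ if the $y_i$ are distinct
elements of $X$ and
\[
A_i\cap X\subseteq\{y_1,\dots,y_{i-1}\}\qquad\text{for }2\le i\le q .
\]
\end{definition}

Every initial segment of a cascade is again a cascade.

\begin{proposition}
\label{prop:cascade}
Let $X$ be $b$-minimal. For every $s\in X$ there is a cascade in $X$ from $s$ to
$b$. If $\Sigma$ is acyclic of depth $D$, there is one of length at most $D+1$.
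\end{proposition}
\bpf Put $y_1=s$, and suppose that $y_1,\dots,y_i$ have been chosen and do not
include $b$. The set $X'=X\setminus\{y_1,\dots,y_i\}$ contains $b$ and is
smaller than $X$, so it is not a support. Hence some implication $A\to y$ has
$y\in X'$ and $A\cap X'=\emptyset$. Take it as $A_{i+1}\to y_{i+1}$. Since $X$
is finite, we eventually reach $b$.

In the acyclic case, apply the same reasoning to $X\setminus\{y_i\}$ whenever
$y_i\ne b$. This gives an implication $A_{i+1}\to y_{i+1}$ with $y_{i+1}\in X$
and $A_{i+1}\cap X\subseteq\{y_i\}$. Because $X$ is a support, $y_i$ does belong
to $A_{i+1}$. The $y_i$ therefore follow a directed path, so they are distinct
and number at most $D+1$. \epf

\begin{lemma}
\label{lem:cut}
Let $Z$ be the cut defined by a cascade in $X$ from $s$ to $a$. Then
$Z\cap X=\emptyset$, and $Z$ meets every support that contains $a$ but not $s$.
\end{lemma}
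\bpf By the definition of a cascade, $Z=(A_2\cup\dots\cup A_q)\setminus X$. This
proves the first claim, and shows that
$A_i\subseteq Z\cup\{y_1,\dots,y_{i-1}\}$. Let $W$ be a support that avoids both
$Z$ and $s=y_1$. If $W$ avoids $y_1,\dots,y_{i-1}$, then it avoids $A_i$, and
hence also $y_i$ by \eqref{eq:supp}. By induction, $a=y_q\notin W$. \epf

\subsection{Sizes of covers}

Fix an integer $L$ with $1\le L\le N$, and set
\begin{equation}
\label{eq:hk}
h=\lfloor\log_2n\rfloor+1,\qquad
k=\Big\lfloor\frac{4N}{L}\ln N\Big\rfloor+1 .
\end{equation}

\begin{theorem}
\label{thm:dich}
Let $X$ be an irreducible support and $\V$ a family of at most $n$ supports. At
least one of the following holds.
\begin{enumerate}
\item[(a)] There are a variable $a\in X$ and at most $h$ cuts of length at most
$L$, all disjoint from $X$, such that every member of $\V$ containing $a$ meets
one of these cuts.
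\item[(b)] The set $X$ is contained in the union of at most $k$ members of $\V$.
\end{enumerate}
If $\Sigma$ is acyclic of depth $D$ and $L=D+1$, the same is true with
$k=\lfloor\log_2N\rfloor+1$.
\end{theorem}
\bpf Let $X$ be $b$-minimal. For each $s\in X$, fix a cascade from $s$ to $b$ as
in Proposition~\ref{prop:cascade}. For $a\in X$, let
\[
R(a)=\{s\in X:\ a\text{ is among the first $L$ terms of the cascade of }s\}.
\]
We need two facts about these sets. The first says that many cascades meet
early.

\begin{lemma}
\label{lem:meet}
For every nonempty $T\subseteq X$, some $a\in X$ satisfies
$|R(a)\cap T|\ge L|T|/(2N)$.
\end{lemma}
\bpf If at least half of the $s\in T$ have cascades of length at most $L$, take
$a=b$ and use $L\le N$. Otherwise, more than $|T|/2$ elements of $T$ each lie in
exactly $L$ of the sets $R(a)$. There are at most $N$ such sets, and the claim
follows by averaging. \epf

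The second fact says that variables whose cascades meet early tend to lie in a
common member of $\V$.

\begin{lemma}
\label{lem:half}
Suppose that (a) fails. Then for every $a\in X$ and every nonempty
$R\subseteq R(a)$, some member of $\V$ contains more than half of $R$.
\end{lemma}
\bpf Assume instead that every member of $\V$ misses at least half of $R$. We
choose cuts one at a time. Let $\V'$ consist of the members of $\V$ that contain
$a$ and avoid all cuts chosen so far. By averaging, some $s\in R$ is missed by
at least half of the members of $\V'$. Choose the cut defined by the segment of
the cascade of $s$ that ends at $a$. It has length at most $L$. By
Lemma~\ref{lem:cut}, it is disjoint from $X$ and meets at least half of the
members of $\V'$. After $h$ steps we have $|\V'|\le n2^{-h}<1$. This gives (a),
a contradiction. \epf

To finish the proof of the theorem, suppose that (a) fails, and cover $X$
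greedily. Let $T$ be the part of $X$ not yet covered. If $T$ is nonempty, choose
$a$ by Lemma~\ref{lem:meet} and apply Lemma~\ref{lem:half} to $R(a)\cap T$. This
produces a member of $\V$ containing at least a fraction $L/(4N)$ of $T$. After
$k$ steps,
\[
|T|\le N\Big(1-\frac{L}{4N}\Big)^k\le Ne^{-kL/(4N)}<1,
\]
so (b) holds.

In the acyclic case we choose all cascades of length at most $L=D+1$. Then
$R(b)=X$, and Lemma~\ref{lem:half} applies to $T$ itself. Each step covers more
than half of $T$, so $\lfloor\log_2N\rfloor+1$ steps suffice. \epf

\section{Improved verification}
\label{sec:alg}

By Lemma~\ref{lem:expose}, it is enough to search for an exposing set. Suppose
that $X$ is missing from the list, and that we have narrowed the variables down
to a set $U\supseteq X$. If alternative (a) of Theorem~\ref{thm:dich} holds,
deleting the cuts from $U$ exposes $X$. If alternative (b) holds, we can replace
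$U$ by the union of the cover. This helps only if the members of the cover have
few variables outside $X$, which we arrange beforehand by the bit guessing
of~\cite{DGW}. A listed support with many variables outside $X$ is easy to hit,
so a few guessed bits remove all such supports.

With $L$, $h$ and $k$ as in Theorem~\ref{thm:dich}, put
\[
g=\lfloor2k\ln n\rfloor+1,\qquad \rho=\lfloor\log_2N\rfloor+1 .
\]

\begin{center}
\fbox{\parbox{0.94\textwidth}{
\textbf{Cut Guessing Algorithm}

Run $\textsc{Search}(E,0)$. If it returns without halting, report that $\W$ is
complete.

\smallskip
$\textsc{Search}(U,t)$:
\begin{enumerate}
\item If $U$ is exposing, output $U$ and halt. Otherwise, if $t=\rho$, return.
\item For every $Z\subseteq U$ with $|Z|\le g$, put $U'=U\setminus Z$ and do
both of the following.
\begin{enumerate}
\item[(a)] For every choice of at most $h$ cuts of length at most $L$, delete
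their union from $U'$. If the resulting set is exposing, output it and halt.
\item[(b)] For every choice of at most $k$ listed supports contained in $U'$,
let $U''$ be their union and call $\textsc{Search}(U'',t+1)$.
\end{enumerate}
\end{enumerate}}}
\end{center}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item[(a)] The algorithm does not know $X$, and most of its guesses are wrong. A
wrong guess only costs time, since every output is checked by peeling.
\item[(b)] The algorithm is deterministic and uses polynomial space.
\end{enumerate}

The analysis rests on the progress made in a single call.

\begin{lemma}
\label{lem:round}
Let $X$ be an irreducible support with $X\subsetneq U$, and let $t<\rho$. Then
$\textsc{Search}(U,t)$ either halts the algorithm or calls
$\textsc{Search}(U'',t+1)$ for some $U''\supseteq X$ with
$|U''\setminus X|\le\frac12|U\setminus X|$.
\end{lemma}
\bpf Write $\omega=|U\setminus X|$. Call a listed support $W\subseteq U$
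\emph{far} if $|W\setminus X|>\omega/(2k)$. In any nonempty family of far
supports, some variable of $U\setminus X$ belongs to more than a fraction
$1/(2k)$ of the members. Choose such variables greedily. Since
$n(1-\frac1{2k})^g<1$, we obtain a set $Z\subseteq U\setminus X$ of size at most
$g$ that meets every far support.

Consider this choice of $Z$ in Step 2, and let $\V$ be the family of listed
supports contained in $U'=U\setminus Z$. No member of $\V$ is far. Apply
Theorem~\ref{thm:dich} to $X$ and $\V$.

In case (a), let $U^*$ be $U'$ with the cuts deleted. Then $X\subseteq U^*$, so
$a\in\inn(U^*)$. A listed support inside $U^*$ belongs to $\V$ and avoids the
cuts, so it does not contain $a$. Thus $U^*$ is exposing, and Step 2(a) halts.

In case (b), let $U''$ be the union of the cover. Then $X\subseteq U''$ and
$|U''\setminus X|\le k\cdot\omega/(2k)=\omega/2$. Step 2(b) makes this call,
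unless the algorithm has already halted. \epf

\begin{theorem}
\label{thm:alg}
Horn verification can be solved in time
\[
S^{O(\sqrt N\log N\log n)}\le 2^{O(\sqrt N\log^3S)} .
\]
For acyclic formulas of depth $D$, it can be solved in time
$S^{O((D+\log^2N)\log n)}$. In both cases a missing irreducible support is found
whenever one exists.
\end{theorem}
\bpf If the algorithm outputs a set, Lemma~\ref{lem:expose} turns it into a
missing irreducible support. Conversely, let $X$ be a missing irreducible
support, and suppose that the algorithm never halts with an output. Apply
Lemma~\ref{lem:round} repeatedly, starting from $U=E$. Since $N2^{-\rho}<1$, we
reach a call with $U=X$ after at most $\rho$ applications. But $X$ is exposing,
so this call halts in Step 1, a contradiction.

Each call tries at most $(N+1)^g\le S^g$ sets $Z$. There are at most
$N(m+1)^{L-1}<S^L$ cuts of length at most $L$. Hence each $Z$ leads to at most
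$S^{Lh}$ tests and at most $S^k$ recursive calls. The recursion has depth
$\rho$, so the total time is
\[
S^{O(\rho(g+k)+Lh)} .
\]
In general, take $L=\min\{N,\lceil\sqrt N\log_2N\rceil\}$. Then $k=O(\sqrt N)$
and $g=O(\sqrt N\log n)$, so both terms of the exponent are
$O(\sqrt N\log N\log n)$. In the acyclic case, take $L=D+1$ and
$k=\lfloor\log_2N\rfloor+1$. Then $\rho(g+k)=O(\log^2N\log n)$ and
$Lh=O((D+1)\log n)$. \epf

The translations follow by standard reductions~\cite{Khardon}. We use the
following result of Angluin, Frazier and Pitt~\cite{AFP}. An unknown Horn
formula with $m$ clauses on $N$ variables can be identified, up to equivalence,
in time polynomial in $m$ and $N$. The learner uses membership queries, together
with equivalence queries whose hypotheses are Horn formulas and which are
answered by counterexamples.

\begin{corollary}
\label{cor:trans}
Each of the following can be done in time $2^{O(\sqrt N\log^3S)}$, where
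$S=N+m+n$.
\begin{enumerate}
\item[(a)] Given a formula with $m$ implications, list its $n$ characteristic
models.
\item[(b)] Given $n$ sets, find a Horn formula whose models are their
intersections. Here $m$ is the least number of implications in such a formula.
\end{enumerate}
\end{corollary}
\bpf For (a), start from the empty list and apply Theorem~\ref{thm:alg} at most
$n+1$ times, adding the new irreducible support each time.

For (b), run the learner. A set $Y$ is an intersection of given sets exactly
when it equals the intersection of those that contain it, which answers
membership queries. For an equivalence query, first check whether $E$ and all
given sets satisfy the hypothesis. Any that does not is a counterexample. If all
do, the hypothesis is definite and the complements of the given sets are
supports of it. Theorem~\ref{thm:alg} then confirms equivalence or returns a
counterexample. \epf

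\section{Matching lower bounds}
\label{sec:hard}

The algorithm is slowest when $X$ contains about $\sqrt N$ cascades of length
about $\sqrt N$ that meet only at their ends, and each guessed bit removes only
one of the competitors that matter. We now show that satisfiability can be
encoded in this configuration.

We use ETH in the following form, which follows from the sparsification
lemma~\cite{IPZ}. There is a constant $c>0$ such that satisfiability of 3-CNF
formulas with $p$ variables and $q$ clauses cannot be decided in time
$2^{c(p+q)}(p+q)^{O(1)}$. Short clauses can be padded with new variables at the
cost of a constant factor in $p+q$, so we may assume that each clause has three
distinct literals.

\subsection{The ladder construction}

Let $\varphi$ be such a formula, with variables $x_1,\dots,x_p$ and clauses
$\ell_{j1}\vee\ell_{j2}\vee\ell_{j3}$ for $1\le j\le q$. The set $E$ consists of
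\begin{itemize}
\item the $2p$ literals $x_i,\bar x_i$, treated as unrelated Horn variables;
\item for each clause $j$, a \emph{ladder} of rungs $z_{j,1},\dots,z_{j,p+2}$;
\item one further variable $b$.
\end{itemize}
For each $j$, the formula $\Sigma_\varphi$ contains the implications
\begin{gather*}
\{z_{j,1}\}\to b,\\
\{z_{j,i+1},x_i\}\to z_{j,i},\qquad
\{z_{j,i+1},\bar x_i\}\to z_{j,i}\qquad(1\le i\le p),\\
\{z_{j,p+2},\ell_{j1}\}\to z_{j,p+1},\qquad
\{\ell_{j2},\ell_{j3}\}\to z_{j,p+2}.
\end{gather*}
It is acyclic, and no implication has more than two premises.

To describe its supports, we assign \emph{exits} to the rungs. For $i\le p$, the
only exit of $z_{j,i}$ is the pair $\{x_i,\bar x_i\}$. The only exit of
$z_{j,p+1}$ is $\{\ell_{j1}\}$. The exits of $z_{j,p+2}$ are $\{\ell_{j2}\}$ and
$\{\ell_{j3}\}$. By \eqref{eq:supp}, a set $X$ is a support if and only if it
satisfies the following two conditions.
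\begin{enumerate}
\item[(S1)] If $b\in X$, then $z_{j,1}\in X$ for every $j$.
\item[(S2)] If $z_{j,i}\in X$, then $X$ contains an exit of $z_{j,i}$, or else
$i\le p+1$ and $z_{j,i+1}\in X$.
\end{enumerate}
In words, a support that enters a ladder must follow it at least as far as the
first exit that the support contains.

The list $\W_\varphi$ has three kinds of members:
\begin{itemize}
\item the singletons $\{\ell\}$, one for each literal $\ell$;
\item the \emph{segments} $\{z_{j,i},\dots,z_{j,t}\}\cup e$, where
$1\le i\le t\le p+2$ and $e$ is an exit of $z_{j,t}$;
\item for $1\le t\le p$, the set
\[
B_t=\{b\}\cup\{z_{j,i}:1\le j\le q,\ 1\le i\le t\}\cup\{x_t,\bar x_t\}.
\]
\end{itemize}
Each of these sets satisfies (S1) and (S2). Each is also irreducible. Indeed, a
segment contains no exit of its earlier rungs, so it is $z_{j,i}$-minimal, and
$B_t$ is $b$-minimal for the same reason. The instance has
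\begin{equation}
\label{eq:size}
N=pq+2p+2q+1\le(p+q+2)^2,\qquad m=q(2p+3),\qquad n=O(p^2q),
\end{equation}
and it can be written down in polynomial time.

\subsection{Analysis}

\begin{theorem}
\label{thm:hard}
Horn verification is coNP-complete, even for acyclic formulas with at most two
premises per implication and lists that consist of irreducible supports. Under
ETH, there is a constant $c>0$ such that it cannot be solved in time
$2^{c\sqrt N}S^{O(1)}$, even with these restrictions.
\end{theorem}
\bpf We show that $\W_\varphi$ is complete if and only if $\varphi$ is
unsatisfiable. Both assertions then follow from Lemma~\ref{lem:expose} and
\eqref{eq:size}.

Suppose first that $\varphi$ is unsatisfiable, and let $X$ be any support. We
must place each element of $X$ in a listed support contained in $X$. A literal
lies in its singleton. For a rung $z_{j,i}\in X$, follow the ladder from
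$z_{j,i}$ until the first rung $z_{j,t}$ that has an exit $e\subseteq X$. By
(S2), such a rung exists and $z_{j,i},\dots,z_{j,t}\in X$. The corresponding
segment is listed and contained in $X$.

It remains to treat the case $b\in X$. By (S1), $X$ contains the first rung of
every ladder. We claim that $X$ contains a pair $\{x_t,\bar x_t\}$. If not, (S2)
gives $z_{j,p+1}\in X$ for every $j$. Applying (S2) at most twice more shows
that $X$ contains one of $\ell_{j1},\ell_{j2},\ell_{j3}$. The literals in $X$
would then be consistent and would meet every clause, which is impossible.

Let $t$ be the least index with $\{x_t,\bar x_t\}\subseteq X$. No rung $z_{j,i}$
with $i<t$ has an exit in $X$. By (S2), $X$ therefore contains the first $t$
rungs of every ladder. Hence $b\in B_t\subseteq X$, and the list is complete.

Conversely, suppose that some assignment satisfies $\varphi$. Put $t_j=p+1$ if
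$\ell_{j1}$ is true, and $t_j=p+2$ otherwise. Then
\[
X=\{b\}\cup\{\text{true literals}\}\cup\{z_{j,i}:1\le j\le q,\ 1\le i\le t_j\}
\]
satisfies (S1) and (S2). It contains no complementary pair of literals, and
hence no $B_t$. The sets $B_t$ are the only listed supports that contain $b$, so
$X$ is not a union of listed supports. \epf

\noindent\textbf{Remark:} The formula $\Sigma_\varphi$ has depth $p+3$. Under
ETH, the exponential dependence on the depth in Theorem~\ref{thm:alg} is
therefore also necessary.

\medskip
We next pass from verification to translation. Recall that a table is an
\emph{Armstrong relation} for $\Sigma$ if the functional dependencies that hold
in it are exactly the consequences of $\Sigma$.

\begin{corollary}
\label{cor:hard}
Unless $\mathrm P=\mathrm{NP}$, neither task in Corollary~\ref{cor:trans} can be
done in time $S^{O(1)}$. Under ETH, neither can be done in time
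$2^{c\sqrt N}S^{O(1)}$, with $c$ as above. Moreover, deciding whether a table is
an Armstrong relation for a given formula is coNP-complete.
\end{corollary}
\bpf Let $Y_1,\dots,Y_n$ be the complements of the members of $\W_\varphi$. Run
the supposed algorithm for task (a) on $\Sigma_\varphi$, or the one for task (b)
on $Y_1,\dots,Y_n$. Stop it after the time allowed for the parameters in
\eqref{eq:size}.

If $\varphi$ is unsatisfiable, the algorithm finishes in time. Its output is
$\{Y_1,\dots,Y_n\}$ in case (a), and a formula equivalent to $\Sigma_\varphi$ in
case (b). If $\varphi$ is satisfiable, it cannot give such an output.
Equivalence of two Horn formulas is tested in polynomial time by forward
chaining, so this decides satisfiability.

For the last claim, form a table with columns $E$ and rows $0,\dots,n$. Row $0$
is zero, and row $i$ has entry $0$ on $Y_i$ and entry $i$ elsewhere. Two
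distinct rows agree exactly on some $Y_i$ or some $Y_i\cap Y_{i'}$. Hence a
dependency holds in the table if and only if every $Y_i$ satisfies it. A family
closed under intersections, including the empty one, is the set of models of the
implications valid in it. So the table is an Armstrong relation for
$\Sigma_\varphi$ exactly when $\W_\varphi$ is complete. For membership in coNP,
apply Lemma~\ref{lem:expose} to the sets on which pairs of rows agree. \epf

A minimum cover of the dependencies of a table has size polynomial in $N$ and
the parameter $m$ of task (b). So does the canonical basis of a formal context,
which has the fewest implications when conclusions may be sets~\cite{GD}. An
output-polynomial algorithm for either would thus solve task (b) in polynomial
time, and none exists unless $\mathrm P=\mathrm{NP}$.

Finally, the hardness is already present for low-density parity check codes.
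Recall that a stopping set is a set of bits that meets no check in exactly one
position.

\begin{corollary}
It is coNP-complete to decide whether every stopping set of a parity check
matrix is a union of members of a given list of stopping sets. This holds even
with row weight at most $5$ and column weight at most $3$.
\end{corollary}
\bpf Membership in coNP is Lemma~\ref{lem:expose}. For hardness, create one
check for each implication $A\to a$ of $\Sigma_\varphi$. It contains one new bit
labeled $a$, and two new bits labeled $y$ for each $y\in A$. Join the bits with
a common label by a path of checks of weight two. A stopping set then contains
all or none of the bits with each label. Such a set meets the check of $A\to a$
exactly once if and only if it includes the label $a$ and no label from $A$.
Stopping sets therefore correspond bijectively to supports, and the
correspondence preserves unions. \epf

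\section{Conclusions}
\label{sec:conc}

We have shown that deciding whether a Horn formula and a list of models describe
the same theory is coNP-complete. For instances of size polynomial in the number
$N$ of variables, we have also determined its complexity under ETH up to
logarithmic factors in the exponent: it lies between $2^{\Omega(\sqrt N)}$ and
$2^{O(\sqrt N\log^3N)}$. The upper bound comes from guessing constraints that
remove the listed competitors of a missing model. The lower bound comes from the
configuration in which such guesses are least effective.

The logarithmic gap remains open, and our algorithm beats exhaustive search only
when $\log^3S$ is small compared with $\sqrt N$. The reduction also needs long
ladders, and Theorem~\ref{thm:alg} shows that acyclic formulas of
polylogarithmic depth can be verified in quasi-polynomial time. Our results
therefore do not decide whether hypergraph dualization, which already arises at
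depth one, is solvable in polynomial time. Nor do they address the corresponding
verification problem for polytopes~\cite{KP}.

\end{document}
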